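\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}-\arabic{equation}}

\def\wt{\widetilde}
\def\ol{\overline}
\def\bbp{\mathbb P}
\def\bbc{\mathbb C}
\def\bbz{\mathbb Z}
\def\bbf{\mathbb F}
\def\cala{\mathcal A}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Universal covers of hyperelliptic fibrations]
{On the universal covers of hyperelliptic fibrations and double planes}
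\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:S\to B$ be a fibration of a smooth projective surface in curves of genus $g$.
The universal cover of $S$ is known to be holomorphically convex if $g\leq 2$.
We show that this does not extend to hyperelliptic fibrations.
For infinitely many $g$ we construct a semi-stable hyperelliptic fibration with a fiber
which consists of rational curves and whose fundamental group has infinite image in $\pi_1(S)$.
From it we obtain a smooth surface, birational to a double plane,
for which the Shafarevich conjecture on holomorphic convexity fails.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\bbc$. By a {\it fibration} $f:S\to B$ of genus $g$ we mean a morphism from a
smooth projective surface onto a smooth projective curve whose general fiber is a connected curve
of genus $g$. It is {\it hyperelliptic} if that curve is hyperelliptic, and {\it semi-stable} if
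all fibers are reduced nodal curves containing no $(-1)$-curve.
A {\it double plane} is a smooth projective surface with a rational map of degree two onto $\bbp^2$.
The lines through a general point of $\bbp^2$ induce on it a pencil of double covers of $\bbp^1$.

A complex manifold is {\it holomorphically convex} if the holomorphic hull of each compact subset
is compact. Our subject is the following question of Shafarevich, usually quoted as a conjecture
(cf. \cite{kollar}).

\begin{conjecture}[Shafarevich]\label{conj}
The universal cover of a smooth projective variety is holomorphically convex.
\end{conjecture}

There are two groups of positive results. The first restricts the fundamental group.
After work of Katzarkov \cite{katzarkov}, Katzarkov and Ramachandran \cite{kr}, and
Eyssidieux \cite{eyssidieux}, it was shown by Eyssidieux, Katzarkov, Pantev and Ramachandran
\cite{ekpr} that
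\begin{equation}\label{linear}
\text{Conjecture \ref{conj} holds for $X$ if $\pi_1(X)$ embeds in some ${\rm GL}_N(\bbc)$.}
\end{equation}
The second restricts the geometry. Gurjar and Shastri \cite{gs} proved the conjecture for elliptic
surfaces, and Gurjar and Purnaprajna \cite{gp} proved it for fibrations of genus two.
Hyperelliptic fibrations form the next natural class. Their fundamental groups were studied by
Xiao \cite{xiao} and by Gurjar, Paul and Purnaprajna \cite{gpp}.

\begin{problem}\label{problem}
Does Conjecture {\rm\ref{conj}} hold for all surfaces with a hyperelliptic fibration,
or at least for all double planes?
\end{problem}

In the opposite direction, Bogomolov and Katzarkov \cite{bk} proposed a plan for counterexamples.
They divide the fundamental group of a fiber by powers of the vanishing cycles, aiming at a quotient
in which the components of a singular fiber carry finite groups while their union carries an
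infinite one. Such quotients belong at first to singular or orbifold surfaces.
To apply the plan to Problem \ref{problem}, one must prove that a suitable quotient is infinite,
and then reach a smooth surface without losing the hyperelliptic involution.
We do both, and answer the two parts of the problem in the negative.

\begin{theorem}\label{main}
For infinitely many $g$ there is a semi-stable hyperelliptic fibration $f:S\to B$ of genus $g$
with a fiber $F_0$ such that
\begin{enumerate}
\item every irreducible component of $F_0$ is a rational curve;
\item the image of $\pi_1(F_0)$ in $\pi_1(S)$ is infinite.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The universal cover of such a surface $S$ is not holomorphically convex,
and $\pi_1(S)$ has no faithful finite-dimensional complex representation.
\end{corollary}

The base $B$ in our construction has large genus. A second construction replaces the ruled surface
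$\bbp^1\times B$ by the plane.

\begin{theorem}\label{plane}
There is a double plane $X$ containing a connected union of rational curves whose fundamental group
has infinite image in $\pi_1(X)$. In particular, Conjecture {\rm\ref{conj}} fails for $X$.
\end{theorem}

The use of powers of vanishing cycles and of infinite chains of compact curves is taken from
\cite{bk}. Infiniteness will come from the weighted form of the Golod--Shafarevich inequality
\cite{golod,ershov}. We claim no priority for the failure of Conjecture \ref{conj} among arbitrary
projective surfaces, nor for the idea of applying that inequality to the groups of \cite{bk}.
The contribution of this paper is the failure for hyperelliptic fibrations and for double planes.
No other counterexample is used in the proofs.

Section \ref{prelim} translates Theorem \ref{main} into a statement on families of marked lines.
Section \ref{monodromy} contains the group theory: on an elliptic curve with $n$ marked torsion
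points, the monodromy has only about $n/2$ independent linking numbers, and this leaves room to
impose whole monodromy orbits of relations.
In Section \ref{proofmain} two cyclic coverings of the line turn these relations into vanishing
cycles of a smooth surface. Section \ref{planes} treats double planes.

\section{Preliminaries}\label{prelim}

\subsection{Fundamental groups of fibrations}
The next two lemmas are standard.

\begin{lemma}\label{chain}
Let $Z$ be a connected union of rational curves on a smooth projective surface $X$.
If $\pi_1(Z)$ has infinite image in $\pi_1(X)$, then the universal cover $\wt X$ is not
holomorphically convex.
\end{lemma}
\begin{proof}
A connected component $\wt Z$ of the preimage of $Z$ is an infinite covering of $Z$, so it is closed
and not compact. The normalizations of the components of $Z$ are simply connected, so all
irreducible components of $\wt Z$ are compact. Every holomorphic function on $\wt X$ is therefore
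constant on $\wt Z$, and the hull of a point of $\wt Z$ contains $\wt Z$.
\end{proof}

\begin{lemma}\label{vertical}
Let $f:S\to B$ be a semi-stable fibration with a section, and $C$ a general fiber.
The kernel of $\pi_1(C)\to\pi_1(S)$ is the smallest monodromy invariant normal subgroup $N$
containing the vanishing cycles.
\end{lemma}
\begin{proof}
Let $B^\circ$ be the set of regular values. The section gives
$\pi_1(f^{-1}B^\circ)=\pi_1(C)\rtimes\pi_1(B^\circ)$.
By van Kampen's theorem, putting back a singular fiber kills its vanishing cycles and a small loop
around it on the section. That loop acts by Dehn twists along vanishing cycles, hence trivially on
$\pi_1(C)/N$. Thus $\pi_1(S)=(\pi_1(C)/N)\rtimes\pi_1(B)$.
\end{proof}

\subsection{Marked lines}
Let $B$ be a smooth projective curve with function field $K$, and let $W\subset\bbp^1(K)$ be a set of
$2g+2\geq6$ points. Over a general point of $B$ this gives a sphere with $2g+2$ punctures.
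A small loop around a puncture is called {\it peripheral}.
Let $\Pi(W)$ be the fundamental group of the punctured sphere modulo the squares of all peripheral
loops. Sending these loops to $1$ defines a homomorphism
$$\varepsilon:\Pi(W)\longrightarrow\bbz/2,$$
whose kernel is the fundamental group of the hyperelliptic curve branched over $W$.
The monodromy of the family acts on $\Pi(W)$ by outer automorphisms preserving $\varepsilon$.

A {\it model} of $W$ at $t\in B$ is an extension of $\bbp^1_K$ to a flat projective family over the
local ring of $t$, whose special fiber $T$ is a nodal tree of lines, and in which the points of $W$
specialize to distinct smooth points of $T$. There is a unique stable model, and every model
contracts onto it \cite{knudsen}. Each node of $T$ has a {\it vanishing loop}. This is an element of
$\Pi(W)$, defined up to inversion, conjugation and monodromy.

\begin{definition}
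A {\it pair} $(W,\Lambda)$ consists of $W$ and a monodromy invariant normal subgroup
$\Lambda\subset\Pi(W)$ of infinite index. An element $c\in\Pi(W)$ is {\it harmless} if
$\langle c\rangle\cap\ker\varepsilon\subset\Lambda$.
The pair is {\it unramified at} $t$ if all vanishing loops of a model at $t$ are harmless.
\end{definition}

Peripheral loops are harmless, and so are powers of harmless elements.
A vanishing loop of any model is trivial, or peripheral, or a vanishing loop of the stable model,
and all those of the stable model occur. So the definition does not depend on the model.
It is also preserved by finite base change. We make such base changes freely and keep the notation.

\begin{lemma}\label{criterion}
Let $(W,\Lambda)$ be a pair which is unramified at every point of $B$.
Assume that at some $t_0\in B$ there is a model in which every component of the special fiber carries
either two points of $W$ or none. Then, after a base change, the hyperelliptic curve branched over
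$W$ gives a semi-stable fibration whose fiber $F_0$ over $t_0$ satisfies {\rm(1)} and {\rm(2)} of
Theorem {\rm\ref{main}}.
\end{lemma}
\begin{proof}
After a base change, the normalization of a model in the hyperelliptic function field has as special
fiber an admissible double cover of $T$ (cf. \cite[\S4]{hm}). This is a nodal curve. The cover is
branched at the points of $W$ and at the nodes whose loop $c$ has $\varepsilon(c)=1$.
The fibers of the minimal regular model $f:S\to B$ differ from these curves only by rational
components. Each nontrivial vanishing cycle of $f$ is a component of the preimage of a vanishing loop
$c$. Hence it is conjugate in $\Pi(W)$ to a generator of $\langle c\rangle\cap\ker\varepsilon$,
and so lies in $\Lambda$.

The points of $W$ give sections of $f$. By Lemma \ref{vertical}, the image of
$\pi_1(C)=\ker\varepsilon$ in $\pi_1(S)$ maps onto the infinite group
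$\ker\varepsilon/(\Lambda\cap\ker\varepsilon)$.
A neighborhood of $F_0$ retracts onto $F_0$ and contains a general fiber, which gives (2).
At $t_0$ every node has an even number of points of $W$ on each side. So each component of $T$ has at
most two branch points, which gives (1).
\end{proof}

\subsection{The Golod--Shafarevich inequality}
Let $\cala=\bbf_2\langle\!\langle y_1,\dots,y_d\rangle\!\rangle$ be the ring of non-commutative power
series. Give each $y_i$ a positive integral weight. For $y\in\cala$ let $v(y)$ be the least weight of
a monomial occurring in $y$, with $v(0)=\infty$.

\begin{theorem}[{\cite{golod}; see \cite[\S\S2 and 4]{ershov} for this form}]\label{GS}
Let $I\subset\cala$ be the closed two-sided ideal generated by a family $\mathcal R$ of series without
constant term. If
$$1-\sum_{i=1}^d s^{v(y_i)}+\sum_{r\in\mathcal R}s^{v(r)}<0$$
for some real number $0<s<1$, then $\cala/I$ is infinite.
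\end{theorem}

\section{Elliptic curves with marked torsion points}\label{monodromy}
Fix $n=2^{16}$. For $\tau$ in the upper half plane $\mathbb H$ put $E=\bbc/(\bbz+\bbz\tau)$ and
$P=\tau/n\in E$. Let $\Gamma\subset{\rm SL}_2(\bbz)$ consist of the matrices congruent to
$\left(\begin{smallmatrix}1&0\\ *&1\end{smallmatrix}\right)$ modulo $n$ and to the identity modulo $2$.
This group is torsion free, and the pairs $(E,P)$ form a family over the modular curve
$Y=\Gamma\backslash\mathbb H$. The image of $\Gamma$ in ${\rm PSL}_2(\bbz)$ has index $3n^2/4$, so
\begin{equation}\label{rank}
\Gamma=\pi_1(Y)\text{ is free of rank }1+n^2/8.
\end{equation}

Put $E'=E/\langle P\rangle$, and choose a base point close to the origin.
The group $\pi_1(E'\setminus0)$ is free on two generators $a,b$, where $b$ is freely homotopic to a
horizontal circle and $x_0=aba^{-1}b^{-1}$ is a small loop around the origin. The group
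$$F=\pi_1(E\setminus\langle P\rangle)$$
is the kernel of the map to $\bbz/n$ given by $a\mapsto1$, $b\mapsto0$.
Let $\sigma$ be the automorphism of $F$ given by conjugation with $a$, and set
$$A=a^n,\qquad b_i=\sigma^i(b),\qquad x_i=\sigma^i(x_0)=b_{i+1}b_i^{-1}.$$
For $0\leq i<n$, the $x_i$ are loops around the $n$ punctures, and the $b_i$ represent the horizontal
circles between consecutive punctures. The group $F$ is free on $A,b,x_0,\dots,x_{n-2}$, and
\begin{equation}\label{surface}
x_{n-1}\cdots x_1x_0=AbA^{-1}b^{-1}.
\end{equation}

As $Y$ is not compact, the normal bundle of the zero section is topologically trivial, and we can
choose the base point continuously over $Y$. Then $\Gamma$ acts on $\pi_1(E'\setminus0)$ by
automorphisms which fix $x_0$ and preserve the map to $\bbz/n$. In particular it acts on $F$.
This section is devoted to the following statement.

\begin{proposition}\label{infinite}
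For every finite set $\mathcal C\subset F$ there is a positive integer $M$ with the following property.
The smallest $\Gamma$-invariant normal subgroup $N$ of $F$ containing
$$x_i^2,\quad b_i^2\quad(0\leq i<n),\qquad c^M\quad(c\in\mathcal C)$$
has infinite index.
\end{proposition}

Embed $F$ in the units of
$\cala=\bbf_2\langle\!\langle\alpha,\beta,\xi_0,\dots,\xi_{n-2}\rangle\!\rangle$ by
$A=1+\alpha$, $b=1+\beta$, $x_i=1+\xi_i$, and use the weights
$$v(\alpha)=v(\beta)=1,\qquad v(\xi_i)=2.$$
Let $\gr=\bigoplus\gr_k$ be the associated graded algebra, which is a free algebra.
By \eqref{surface} we have $v(x_{n-1}-1)=2$. Writing $\xi_{n-1}$ for its leading form, we get
\begin{equation}\label{graded}
\gr=\bbf_2\big\langle\alpha,\beta,\xi_i\ (i\in\bbz/n)\big\rangle\Big/\Big(\sum_i\xi_i+[\alpha,\beta]\Big).
\end{equation}
The automorphism $\sigma$ and the elements of $\Gamma$ extend continuously to $\cala$.
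They send each $x_i$ to a conjugate of some $x_j$, so they preserve $v$.
On $\gr$, the automorphism $\sigma$ fixes $\alpha$ and $\beta$ and sends $\xi_i$ to $\xi_{i+1}$.
The group $\Gamma$ acts trivially on $\gr_1=H_1(E,\bbf_2)$ and fixes each puncture, so it acts
trivially on $\gr$. Hence $\Gamma=\Gamma_1$, where
$$\Gamma_k=\{\gamma\in\Gamma:\ v(\gamma y-y)\geq v(y)+k\ \text{ for all }y\in\cala\}$$
is a weighted version of the Andreadakis--Johnson filtration.
For $\gamma\in\Gamma_k$, the operator $\gamma-1$ induces a derivation $D_\gamma$ of $\gr$ of degree $k$.
The map $\gamma\mapsto D_\gamma$ identifies $\Gamma_k/\Gamma_{k+1}$ with an $\bbf_2$-vector space of
derivations. Let $r_k$ be its dimension.

\begin{lemma}\label{inner}
For $\gamma\in\Gamma_k$ there is a unique $\omega\in\gr_k$, depending linearly on $D=D_\gamma$,
such that $D-\sigma D\sigma^{-1}=\ad\omega$. Moreover
\begin{equation}\label{Dxi}
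D\xi_i=[\,\omega+\sigma\omega+\dots+\sigma^{i-1}\omega,\ \xi_i\,]\qquad(0\leq i<n).
\end{equation}
\end{lemma}
\begin{proof}
The automorphism $\theta=\gamma\sigma\gamma^{-1}\sigma^{-1}$ is conjugation with
$e=\gamma(a)a^{-1}\in F$. The operator $\theta-1$ raises $v$ by at least $k$, and in degree $k$ it
induces $D-\sigma D\sigma^{-1}$. If $v(e-1)<k$, the leading form of $e-1$ would be central in $\gr$.
But the center of $\gr$ is $\bbf_2$. So $v(e-1)\geq k$, and we take for $\omega$ the part of $e-1$ of
weight $k$. Uniqueness and linearity hold because $\ad$ is injective in positive degrees.
Since $\gamma$ fixes $x_0$, we have $D\xi_0=0$. Now \eqref{Dxi} follows by induction from
$D\xi_{i+1}=\sigma(D\xi_i)+[\omega,\xi_{i+1}]$.
\end{proof}

\begin{lemma}\label{ranks}
We have $r_1\leq12$, $\ r_2\leq n/2+29$, and $r_3\leq 6n+64$.
\end{lemma}
\begin{proof}
Let $\Omega_k\subset\gr_k$ be the space of the elements $\omega$ given by Lemma \ref{inner}.
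If $\omega=0$, then $D$ kills all $\xi_i$ and commutes with $\sigma$. It is then determined by the two
$\sigma$-invariant elements $D\alpha$ and $D\beta$. Thus
$$r_k\leq\dim\Omega_k+2\dim\gr_{k+1}^{\sigma}.$$
The kernel and the cokernel of $\sigma-1$ on $\gr_{k+1}$ have the same dimension.
So $\dim\gr_{k+1}^\sigma$ is at most the number of $\sigma$-orbits of monomials of weight $k+1$ in the
generators of \eqref{graded}. For $k=1,2,3$ these numbers are $5$, $12$ and $n+28$.
As $\dim\gr_1=2$ and $\dim\gr_3\leq4n+8$, the bounds on $r_1$ and $r_3$ follow.
It remains to show that $\dim\Omega_2\leq n/2+5$.

The quotient of $\gr$ by the ideal $(\alpha,\beta)$ is the tensor algebra of
$V=\bigoplus_i\bbf_2\xi_i\big/\sum_i\xi_i$. Let $\bar\omega=\sum_{j\in\bbz/n}l_j\xi_j$ be the image of
$\omega\in\Omega_2$ in $V$. By \eqref{graded}, the element
$\sum_iD\xi_i=[D\alpha,\beta]+[\alpha,D\beta]$ lies in $(\alpha,\beta)$. So \eqref{Dxi} gives
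$$\sum_{i,j=0}^{n-1}(L_{ij}+L_{ji})\,\xi_i\otimes\xi_j=0\ \text{ in }V\otimes V,
\qquad\text{where }L_{ij}=\sum_{m=0}^{i-1}l_{j-m}.$$
For $0\leq j\leq n-2$, let $e_j$ be the linear form on $V$ which is $1$ on $\xi_j$ and $\xi_{j+1}$
and $0$ on the other $\xi_i$. Apply $e_0\otimes e_j$ and use $L_{i+1,j}+L_{ij}=l_{j-i}$. We obtain
$$l_j+l_{j+1}=l_{-j}+l_{-j+1}.$$
Thus $j\mapsto l_j+l_{j+1}$ is an even function on $\bbz/n$. This function determines $\bar\omega$,
and the even functions form a space of dimension $n/2+1$.
The kernel of $\gr_2\to V$ has dimension $4$, so $\dim\Omega_2\leq n/2+5$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{infinite}}]
The images of the $\Gamma_k$ form a flag in $H_1(\Gamma,\bbf_2)$, whose successive quotients have
dimension at most $r_k$. We can therefore lift a basis of $H_1(\Gamma,\bbf_2)$ to elements
$\gamma_j\in\Gamma_{k_j}$ with $1\leq k_j\leq4$, in such a way that each $k\leq3$ occurs at most $r_k$
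times among the $k_j$. Put $s=1/230$. By \eqref{rank} and Lemma \ref{ranks},
$$\begin{aligned}
h:=\sum_js^{k_j}&\leq12s+\Big(\frac n2+29\Big)s^2+(6n+64)s^3+\Big(1+\frac{n^2}8\Big)s^4\\
&<0.053+0.620+0.033+0.192<0.9.
\end{aligned}$$

Let $M$ be a power of $2$, and let $\mathcal R_0$ consist of the elements
$$b^2-1,\qquad b_i^2-b^2\ \ (0<i<n),\qquad x_i^2-1\ \ (0\leq i<n),\qquad c^M-1\ \ (c\in\mathcal C).$$
We are in characteristic two and $v(b_i-b)\geq2$, so on these four kinds of elements $v$ is at least
$2$, $3$, $4$ and $M$ respectively. For $M$ large we get
$$\sum_{r\in\mathcal R_0}s^{v(r)}\leq s^2+ns^3+ns^4+|\mathcal C|\,s^M<0.01.$$
Let $\mathcal R$ be the family of all elements
$(\gamma_{j_1}-1)\cdots(\gamma_{j_m}-1)\,r$ with $m\geq0$ and $r\in\mathcal R_0$. Then
$$\sum_{r\in\mathcal R}s^{v(r)}<\frac{0.01}{1-h}<0.1,\qquad\text{while}\qquad 2s+(n-1)s^2>1.2.$$
By Theorem \ref{GS}, the quotient of $\cala$ by the closed ideal $I$ generated by $\mathcal R$ is infinite.

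We claim that $\gamma r\in I$ for all $\gamma\in\Gamma$ and $r\in\mathcal R_0$.
On each finite ring $\cala/\{v>k\}$ the group $\Gamma$ acts through a finite $2$-group.
By Burnside's basis theorem the $\gamma_j$ generate this group, and since it is finite they generate
it as a monoid. So $\gamma$ acts there as a polynomial in the operators $\gamma_j-1$.
Hence $\gamma r\in I+\{v>k\}$ for every $k$, and the claim follows because $I$ is closed.

Consequently $F\to(\cala/I)^\times$ factors through $F/N$.
The image spans a dense subspace of $\cala/I$. If $F/N$ were finite, $\cala/I$ would be finite too.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollary}\label{proofmain}
We first derive from Proposition \ref{infinite} a pair which may ramify only at the cusps.
What matters afterwards is that its special fibers there are chains.

\begin{lemma}\label{start}
There are a pair $(W,\Lambda)$ over a curve $B$ with $|W|=n/2+4$, an integer $M\geq1$, and disjoint
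finite sets $\Sigma_1\neq\emptyset$ and $\Sigma_2$ in $B$, with the following properties.
\begin{enumerate}
\item The pair is unramified outside $\Sigma_1\cup\Sigma_2$.
\item At each point of $\Sigma_1$ there is a model whose special fiber is a chain, with two points of
$W$ on each end component and at most one on every other component.
Its vanishing loops satisfy $c^2\in\Lambda$.
\item At each point of $\Sigma_2$ there is a model whose special fiber is a chain.
Its vanishing loops satisfy $c^M\in\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The involution $\iota(z)=P-z$ of $E$ is defined over $Y$ and preserves $\langle P\rangle$.
As $n$ is even, none of its four fixed points lies in $\langle P\rangle$.
Let $B$ be a finite cover of the compactification of $Y$ over which all $2n$-torsion points of $E$ are
rational. Let $W\subset E/\iota\cong\bbp^1$ be the image of $\langle P\rangle$ and of the fixed points.
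It has $n/2+4$ elements. Over $Y$ they stay distinct, so (1) will hold for any $\Lambda$.
Let $\Sigma_1$ be the set of points over the cusp $\tau=i\infty$, and $\Sigma_2$ the set of points over
the other cusps.

At a point of $\Sigma_1\cup\Sigma_2$ the curve $E$ degenerates to a N\'eron polygon, and the
$2n$-torsion points specialize to distinct smooth points. The involution $\iota$ reflects the polygon.
It preserves two opposite components, each of which contains two fixed points, and it fixes no node.
The quotient is a model of $W$ whose special fiber is a chain.
Each of its vanishing loops is the homeomorphic image of a vanishing circle of the polygon.

At $\tau=i\infty$ the components are distinguished by the height ${\rm Im}\,z/{\rm Im}\,\tau$ modulo $1$.
The point $jP$ has height $j/n$, and the fixed points have heights $\frac1{2n}$ and $\frac1{2n}+\frac12$.
This gives the distribution of $W$ stated in (2). The vanishing circles there are horizontal,
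so they represent the elements $b_i^{\pm1}$ up to conjugation and the action of $\Gamma$.

Join the base point of $B$ to each point of $\Sigma_2$ by a path, and let $\mathcal C\subset F$
represent the vanishing circles of all nodes of these polygons.
Take $M$ and $N$ from Proposition \ref{infinite}.
The map $E\to E/\iota$ identifies the quotient of $F$ by the relations $x_i^2=1$ with a subgroup of
index two in $\Pi(W)$. Let $\Lambda$ be the image of $N$. It has infinite index.
The outer automorphism $\iota$ of $F$ commutes with $\Gamma$. Up to conjugation and inversion it
permutes the $x_i$, the $b_i$, and the elements of $\mathcal C$.
So $\Lambda$ is normal in $\Pi(W)$. It is monodromy invariant, and it contains the powers required
in (2) and (3).
\end{proof}

Next we describe an operation on pairs. Let $p,q\in\bbp^1(K)\setminus W$ be distinct, and choose a
coordinate with $p=0$ and $q=\infty$. Put $\kappa(u)=u^m$, and make a base change so that
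$W'=\kappa^{-1}(W)$ consists of rational points. As $\kappa$ is unramified over $W$, it induces a
homomorphism
$$\kappa_*:\Pi(W')\longrightarrow\Pi(W).$$
It is compatible with $\varepsilon$ and with the monodromy, and its image has finite index.
So $(W',\kappa_*^{-1}\Lambda)$ is again a pair, which we call the {\it pull-back of degree $m$ along}
$p,q$. An element $c$ is harmless for it if and only if $\kappa_*c$ is harmless for $(W,\Lambda)$.

\begin{lemma}\label{kummer}
Let $T$ be the special fiber of a model of $W\cup\{p,q\}$ at $t$, and call the chain of components
joining $p$ to $q$ its axis. After a base change, $W'$ has a model whose special fiber $T'$ maps to $T$
as follows.
\begin{enumerate}
\item Over a component of the axis there is one component, mapping with degree $m$.
Over a node joining two such components there is one node, and $\kappa_*$ sends its loop to the $m$-th
power of the loop below.
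\item Over each subtree attached to the axis there are $m$ isomorphic copies of it.
For their nodes, including the attaching ones, $\kappa_*$ sends each loop to the loop below.
\end{enumerate}
In particular, if $(W,\Lambda)$ is unramified at $t$, so is the pull-back at all points over $t$.
\end{lemma}
\begin{proof}
Make a base change whose ramification index at $t$ is divisible by $m$, and normalize the model in the
covering $\kappa$. The result is an admissible cyclic cover. The covering is classified by the winding
number around $p$ modulo $m$. This number is $\pm1$ for the loops separating $p$ from $q$, and it is $0$
for all other vanishing loops. So over a component of the axis the cover is totally ramified at exactly
two points and unramified elsewhere, and over any other component it is trivial.
This proves (1) and (2). The last assertion holds because powers of harmless elements are harmless.
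\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
We start from the pair of Lemma \ref{start} and pull back twice. After each base change,
$\Sigma_1$ and $\Sigma_2$ are replaced by their preimages.
By weak approximation in $K$, we may prescribe at finitely many points of $B$ the smooth points of given
models to which $p$ and $q$ specialize.

\smallskip
{\it First pull-back.}
At each point of $\Sigma_2$, let $p$ and $q$ specialize to unmarked smooth points of the two end
components. At each point of $\Sigma_1$, let $p$ have the same specialization as a point of $W$ on one
end component, and let $q$ do so on the other. There we obtain a model of $W\cup\{p,q\}$ by adding one
component at each end. The two new vanishing loops are peripheral for $W$, and now every component
carries at most one point of $W$. In both cases the axis is the whole special fiber.

Let $(W_1,\Lambda_1)$ be the pull-back of degree two. By Lemma \ref{kummer}, it has models at
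$\Sigma_1\cup\Sigma_2$ whose special fibers are chains, and whose vanishing loops map to the squares of
the previous ones. At $\Sigma_1$ these squares lie in $\Lambda$, and each component carries two points
of $W_1$ or none. So $(W_1,\Lambda_1)$ is unramified outside $\Sigma_2$.
At $\Sigma_2$ its vanishing loops satisfy $c^M\in\Lambda_1$.

\smallskip
{\it Second pull-back.}
Choose new points $p,q$ on the new line. At each point of $\Sigma_2$, let them again specialize to
unmarked smooth points of the two end components. At each point of $\Sigma_1$, let both specialize to
the same unmarked smooth point. There the axis is a single new component, which carries no point of $W_1$.

Let $m$ be a positive multiple of $M$, and let $(W_2,\Lambda_2)$ be the pull-back of degree $m$.
It is unramified outside $\Sigma_2$ by the last assertion of Lemma \ref{kummer}.
At $\Sigma_2$ all its vanishing loops map to elements $c^m\in\Lambda_1$, so it is unramified there too.
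At $\Sigma_1$ its special fiber consists of one unmarked component with $m$ copies of the previous chain
attached. Every component thus carries two points of $W_2$ or none.

Lemma \ref{criterion} now gives the required fibration. Since $|W_2|=2m(n/2+4)$, its genus is
$g=32772\,m-1$, where $m$ is any positive multiple of $M$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor}}]
The first assertion is Lemma \ref{chain} applied to $F_0$. The second then follows from \eqref{linear}.
\end{proof}

\begin{remark}
The genera obtained are very large. The argument says nothing about hyperelliptic fibrations of small
genus, for instance of genus three.
\end{remark}

\section{Double planes}\label{planes}
We deduce Theorem \ref{plane} from a result which transplants a double point into a double plane.
Its proof combines generic projections, familiar in this context from the work of Moishezon and Teicher
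\cite{mt}, with the classical device of removing ramification by extracting roots.

\begin{proposition}\label{transplant}
Let $\ol S$ be a normal projective surface whose singular points have multiplicity two, and
$S\to\ol S$ its minimal resolution. Let $Z\subset S$ be the exceptional curve over one singular point
$o$, and assume that $\pi_1(Z)$ has infinite image in $\pi_1(S)$.
Then there is a double plane $X$ with an open subset which is an iterated blow-up of a neighborhood of
$Z$, such that the total transform of $Z$ has a fundamental group with infinite image in $\pi_1(X)$.
\end{proposition}

Take a general net in a sufficiently ample linear system on $\ol S$. It defines a finite morphism
$\psi:\ol S\to\bbp^2$, say of degree $d$, with branch curve $R$. We use the usual description of a
generic projection (cf. \cite{cf}; for a system separating enough jets it is a dimension count on the
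smooth locus). Over a point of $R$ the map $\psi$ is \'etale except for one of the following:
\begin{itemize}
\item one fold point, and $R$ is smooth there;
\item two fold points, and $R$ has a node;
\item one point of the form $(s,t)\mapsto(s,t^3+st)$, and $R$ has an ordinary cusp;
\item one singular point of $\ol S$, at which $\psi$ has local degree two.
\end{itemize}
In the last case the local degree of a general projection equals the multiplicity. No other point of
that fiber is critical, since this would impose three conditions on a point of a surface.
Let $\Xi$ be the finite set of nodes and cusps of the second and third cases.

Put $G=\pi_1(S)$ and $U=\bbp^2\setminus R$. The part of the universal cover of $S$ lying over
$\psi^{-1}(U)$ is a covering of $U$, whose fiber is a free $G$-set with $d$ orbits.
Its monodromy is a homomorphism
$$\rho:\pi_1(U)\longrightarrow G^d\rtimes\mathfrak S_d.$$
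Let $X_0\to\bbp^2$ be the normal double cover defined by the sign of the permutation.
It is branched along $R$. Let $X_1$ be the minimal resolution of the part of $X_0$ over
$\bbp^2\setminus\Xi$. If a smooth surface maps to $\bbp^2$ with image meeting $U$, we say that $\rho$
{\it extends} to it when the pull-back of $\rho$ factors through its fundamental group.
This means that $\rho$ kills the meridians of all curves lying over $R$.

\begin{lemma}\label{local}
{\rm(1)} The local monodromy group of $\rho$ at a point of $\Xi$ has exponent dividing $6$.

{\rm(2)} The homomorphism $\rho$ extends to $X_1$. Over a small ball around $\psi(o)$, the surface $X_1$
is isomorphic to a neighborhood of $Z$ in $S$, and $\rho(\pi_1(Z))$ is infinite.
\end{lemma}
\begin{proof}
Let $\Delta$ be a small ball around a point of $R$. In the first three cases, each component of
$\psi^{-1}(\Delta)$ lies in a simply connected open subset of $S$. So the local monodromy group embeds
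in $\mathfrak S_d$, and it is $\bbz/2$, $(\bbz/2)^2$ or $\mathfrak S_3$ respectively.
This proves (1), and shows that $\rho$ kills the meridians of the ramification curve of $X_0$.

In the fourth case, let $V$ be the component of $\psi^{-1}(\Delta)$ containing the singular point, and
$\wt V\subset S$ its minimal resolution. Over $\Delta$, the normal double covers $V$ and $X_0$ have the
same monodromy, so they are isomorphic. After pulling back to $V$, the $d$ sheets of $\psi$ over $U$
become $d$ maps to $S$: the inclusion, its composite with the covering involution of $V$, and $d-2$ maps
which factor through $\Delta$. All of them extend to holomorphic maps $\wt V\to S$.
Hence $\rho$ extends to a homomorphism $\pi_1(\wt V)\to G^d$ whose first component is induced by the
inclusion. This proves (2).
\end{proof}

It remains to deal with $\Xi$, by a covering of the plane which is again rational.

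\begin{lemma}\label{roots}
There are an affine chart $\bbc^2\subset\bbp^2$ containing $\Xi$ and $\psi(o)$, and a finite polynomial
map $\Phi:\bbc^2\to\bbc^2$, with the following properties.
\begin{enumerate}
\item $\Phi$ is \'etale at some point $o'$ over $\psi(o)$.
\item Near each point of $\Phi^{-1}(\Xi)$, the homomorphism $\rho$ extends to a resolution of the
pull-back of $X_0$ by $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose affine coordinates $(x,y)$ such that $x$ separates the points of $\Xi\cup\{\psi(o)\}$.
By interpolation we find a polynomial $p$ such that $z=y-p(x)$ does not vanish at $\psi(o)$, while the
curve $z=0$ meets $R$ with multiplicity exactly two at each point of $\Xi$.
By Weierstrass preparation, at such a point there are local coordinates $(\zeta,z)$ in which $R$ is
$$\zeta^2=z^ke(z),\qquad e(0)\neq0,\quad k\in\{2,3\}.$$
Put $\Phi_1(x,w)=(x,\,w^6+p(x))$. This map is \'etale over $\psi(o)$.
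Each point of $\Xi$ has a single preimage, with local coordinates $(\zeta,w)$ and $z=w^6$.

Now choose general linear coordinates $(x',y')$ on the source. They can be taken so that $x'$ separates
the preimages of $\Xi\cup\{\psi(o)\}$, and so that the arcs $\zeta=0$ are graphs over the $x'$-axis.
By interpolation there is a curve $y'=p'(x')$ which misses $\Phi_1^{-1}(\psi(o))$ and is given near each
point of $\Phi_1^{-1}(\Xi)$ by $\zeta=\delta(w)$ with $\delta=O(w^{10})$.
Let $\Phi_2$ extract a sixth root of $y'-p'(x')$, and put $\Phi=\Phi_1\circ\Phi_2$.
Then (1) holds. At a point over $\Xi$ there are local coordinates $(u,w)$ in which
$$\Phi:\quad\zeta=u^6+\delta(w),\qquad z=w^6.$$

The curve $R'=\Phi^{-1}(R)$ has the local equation
$$u^{12}-e(0)\,w^{6k}+(\text{terms above the Newton segment})=0.$$
It is Newton non-degenerate, so a toric modification of the $(u,w)$-plane makes its strict transform
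smooth and transverse to the exceptional curves. The meridian of an exceptional curve is a loop
$u=\lambda t^i$, $w=t^j$, where $i,j\geq1$, the constant $\lambda$ is general, and $t$ runs over a small
circle. Its image under $\Phi$ is the case $\theta=1$ of
$$\zeta=\lambda^6t^{6i}+\theta\,\delta(t^j),\qquad z=t^{6j}\qquad(0\leq\theta\leq1).$$
Since $10>3k$, the leading term of $\zeta^2-z^ke(z)$ in $t$ does not depend on $\theta$.
So this is a homotopy in the complement of $R$. At $\theta=0$ the loop depends only on $t^6$, so it is a
sixth power. By Lemma \ref{local}(1) it is killed by $\rho$.

In particular the sign is trivial on these meridians. The double cover of the toric modification is thus
branched only along the strict transform of $R'$, and it is smooth. Its meridians are lifts of the
meridians just considered, or map to squares of meridians of $R$. All are killed by $\rho$, which
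proves (2).
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{transplant}}]
The pull-back of $X_0$ by $\Phi$ is irreducible, because it is branched near $o'$.
Let $X$ be a smooth projective model of it. Then $X$ is a double plane.
After blowing up, we may assume that $X$ maps holomorphically to the projective closure of the source of
$\Phi$, to $X_1$ over $\bbp^2\setminus\Xi$, and to the resolutions of Lemma \ref{roots}(2) near $\Xi$.
No curve at infinity maps to $\Xi$, since $\Phi$ is proper.

Take a curve in $X$ lying over $R$, and a small disc transverse to it at a general point.
This disc maps into $X_1$ or into one of those resolutions. As $\rho$ extends to all of them, it kills
the boundary of the disc. Hence $\rho$ extends to $X$.

Over a ball around $o'$, the map $X\to X_1$ is a composite of blow-ups onto a neighborhood of $Z$.
Blow-ups do not change the fundamental group of this neighborhood. By Lemma \ref{local}(2), the
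fundamental group of the total transform of $Z$ has infinite image under $\rho$, and therefore in
$\pi_1(X)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{plane}}]
Take a fibration constructed in Section \ref{proofmain}, with branch set $W_2\subset\bbp^1(K)$ and with
$F_0$ lying over $t_0\in B$. Choose a coordinate $u$ on $\bbp^1_K$ which is finite on $W_2$.
Multiplying it by a function vanishing to high order at $t_0$, we may assume that all points of $W_2$
specialize to $u=0$ there. Let $\ol S$ be the normalization of $\bbp^1\times B$ in the function field of
the surface. It is a normal projective double cover of a smooth surface, so its singular points have
multiplicity two. Let $o$ be the point over $(0,t_0)$, and $Z$ its preimage in the minimal resolution.

Every component of $Z$ is birational to a component of $F_0$ or to an exceptional curve of a blow-up,
so it is rational. Any neighborhood of $Z$ contains the part of a nearby fiber $C$ lying over a disc
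which contains all the branch points. This part is the complement of two discs in $C$, so its
fundamental group maps onto $\pi_1(C)$. The fundamental group of a smooth projective surface is a
birational invariant, and $\pi_1(C)$ has infinite image in it by the proof of Lemma \ref{criterion}.
Hence $\pi_1(Z)$ has infinite image. In particular $Z$ is a curve and $o$ is singular.

Proposition \ref{transplant} now gives a double plane $X$, in which the total transform of $Z$ is a
connected union of rational curves with infinite image in $\pi_1(X)$.
By Lemma \ref{chain}, the universal cover of $X$ is not holomorphically convex.
\end{proof}

\end{document}
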